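\documentclass[a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Th}[Lemma]{Theorem}
\newtheorem{Prop}[Lemma]{Proposition}
\newtheorem{Cor}[Lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{Def}[Lemma]{Definition}
\newtheorem{Exs}[Lemma]{Examples}
\newtheorem{Rem}[Lemma]{Remark}

\newcommand{\cC}{\mathcal{C}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\Inv}{\operatorname{Inv}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Mod}{\operatorname{Mod}}
\newcommand{\Rep}{\operatorname{Rep}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Tor}{\operatorname{Tor}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Fr}{\operatorname{Fr}}
\newcommand{\Vect}{\mathrm{Vec}}
\newcommand{\Ver}{\mathrm{Ver}}

\begin{document}

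\title[Tannaka duality without a growth condition]{Tannaka duality in positive characteristic\\ without a growth condition}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine which symmetric tensor categories of characteristic $p$, of arbitrary growth, have a fibre functor over an almost ring in the sense of Faltings and Gabber--Ramero. They are the Frobenius exact ones in which $\widehat H^0(C_p,X^{\otimes p})$ embeds in $\Sym^pX$ for every object $X$. After an extension of scalars to an almost ring, such a category becomes the category of representations of a flat affine group scheme.

For $p=2$ the criterion is Frobenius exactness alone. This gives a version of the theorem of Coulembier, Etingof and Ostrik in characteristic $2$ with no hypothesis of moderate growth. As an application, we find the representations of the symmetric groups that arise from the braiding in all these categories.
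\end{abstract}

\maketitle

Deligne \cite{D1} showed that a symmetric tensor category of characteristic zero has a fibre functor over a commutative ring exactly when each of its objects is killed by an exterior power. He later proved that every such category of moderate growth comes from a supergroup \cite{D2}. In characteristic $p$ the Frobenius functor enters the picture. Coulembier \cite{Co1} used it to characterize Tannakian categories, and Coulembier, Etingof and Ostrik \cite{CEO} proved that a category of moderate growth has a fibre functor to the Verlinde category $\Ver_p$ if and only if it is Frobenius exact. For finite categories that are not Frobenius exact, fibre functors to the higher Verlinde categories of \cite{BEO} have been obtained recently \cite{OAI,CF}.

Moderate growth, which means that the length of $X^{\otimes n}$ grows at most exponentially, cannot be omitted from any of these theorems. Many interesting categories fail to have it, starting with the interpolation categories $\Rep GL_t$ and $\Rep S_t$ \cite{D3,EHO}. The problem of extending the Tannakian description to them has remained open, even in the Frobenius exact case; see the introduction and \S5.1 of \cite{Co2}. The embedding theorem of Ph\`ung H\^o Hai \cite{Hai} needs no growth condition, but it takes values in bimodules and so it forgets the symmetry.

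In this paper we keep the symmetry and the commutative ring, and we replace modules by almost modules. That is, we neglect the modules killed by an idempotent ideal $\m$, under the usual assumption of \cite{GR} that $\m\otimes\m$ is flat. A module is dualizable in this setting as soon as each $\varepsilon\in\m$ acts on it through a finitely generated free module. The rank of the free module may depend on $\varepsilon$, and this leaves room for any rate of growth. For this target we solve the problem completely.

To describe the answer, let $\Phi X=\widehat H^0(C_p,X^{\otimes p})$ be the Tate cohomology of the cyclic permutation of the factors. If $X$ is a vector space, $\Phi X$ is its Frobenius twist. So for vector spaces $\Phi$ is exact and $\Phi X$ embeds in $\Sym^pX$. We prove in Theorem~\ref{main} that a tensor category has a fibre functor over an almost ring if and only if it has these two properties. In this case it becomes, over an almost ring, the category of representations of a flat affine group scheme. The second property is automatic for $p=2$. There we obtain a characterization of all Frobenius exact categories (Corollary~\ref{two}). For odd $p$ it is a real restriction, which excludes super vector spaces and $\Ver_p$; we do not study almost modules internal to those categories. Our construction also works in characteristic zero, where it meets no obstruction.

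The necessity of the conditions is proved in section~\ref{sec:almost}. For the converse we follow the plan of \cite[\S7]{D1}, which is to build an algebra inside the category over which every object simplifies. The difficulty is to show that this algebra does not collapse. In section~\ref{sec:wreath} we pass from degree $p$ to all degrees along a chain of wreath products. In section~\ref{sec:factor} we deduce a flatness property in low degrees, which allows us to make a nilpotent scalar factor through a free module without lowering its order of nilpotence. The group scheme is constructed in section~\ref{sec:reconstruct}. Finally, in section~\ref{sec:young} we show that the braiding of these categories produces only Young modules, and that all their Koszul complexes are exact.

\section{On almost fibre functors}\label{sec:almost}

Throughout, $k$ is an algebraically closed field of characteristic $p\ge0$. Algebras, other than group algebras, are commutative and unital. A \emph{tensor category} $\cC$ is an essentially small $k$-linear abelian rigid symmetric monoidal category in which $\End(\one)=k$ and all objects have finite length.

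We use the following standard facts \cite{D1,D2}. The object $\one$ is simple. The ind-completion $\Ind\cC$ is a Grothendieck category. Its tensor product is exact and commutes with colimits, and the product of two nonzero objects is nonzero. We identify a vector space $U$ with $U\otimes\one$. The functor $\Inv=\Hom(\one,-)$ commutes with direct sums and direct limits.

There is an exact faithful $k$-linear functor $\Omega\colon\cC\to\Vect$ to finite dimensional spaces, in general not monoidal \cite[Theorem~1.9.15]{EGNO}. A bilinear bifunctor on $\cC$ that is exact in each variable induces an exact functor on the Deligne product $\cC\boxtimes\cC$ \cite[Proposition~1.11.2]{EGNO}. The simple objects of $\cC\boxtimes\cC$ are the external products of simple objects. So, if $\Omega'$ is a second functor like $\Omega$, both functors
\begin{equation}\label{compare}
\cC\xleftarrow{\ \otimes\ }\cC\boxtimes\cC\xrightarrow{\ \Omega\boxtimes\Omega'\ }\Vect
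\end{equation}
are exact and faithful.

A \emph{basic setup} is a $k$-algebra $V$ with an ideal $\m=\m^2$ such that $\widetilde\m=\m\otimes_V\m$ is flat. The main example is a non-discrete valuation ring of rank one with its maximal ideal. In a $V$-linear Grothendieck category $\mathcal K$, an object is \emph{almost zero} if $\m$ kills it. These objects are closed under subquotients, extensions and colimits, and $\mathcal K^a$ denotes the quotient category. A morphism is an \emph{almost isomorphism} if its kernel and cokernel are almost zero. We recall a well known criterion.

\begin{Lemma}\label{almostiso}
A morphism $f\colon N\to N'$ is an almost isomorphism if and only if, for each $\varepsilon\in\m$, there is $g\colon N'\to N$ with $gf=\varepsilon$ and $fg=\varepsilon$. In particular, $V$-linear functors, adjunctions between them and $V$-bilinear tensor products descend to the categories $\mathcal K^a$.
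\end{Lemma}

\begin{proof}
If $\varepsilon_1$ kills the cokernel and $\varepsilon_2$ kills the kernel, then $\varepsilon_1\varepsilon_2$ is dealt with by
\[
g\colon N'\xrightarrow{\varepsilon_1}\operatorname{im}f\cong N/\ker f\xrightarrow{\varepsilon_2}N.
\]
Every element of $\m$ is a sum of such products. The converse is clear. The last assertion follows because $\mathcal K^a$ is the localization of $\mathcal K$ at the almost isomorphisms.
\end{proof}

For a $V$-algebra $R$, let $\cC_R$ be the category of $R$-modules in $\Ind\cC$. Both $\cC_R^a$ and $(\Mod R)^a$ are symmetric monoidal under $\otimes_R$.

\begin{Def}
Let $(V,\m)$ be a basic setup and let $R$ be a $V$-algebra with $\m R\ne0$. An \emph{almost fibre functor} over $R$ is an exact $k$-linear symmetric monoidal functor $\omega\colon\cC\to(\Mod R)^a$. A \emph{flat affine group scheme $G$ over $R^a$} is given by a commutative Hopf algebra $\cO$ in $(\Mod R)^a$ such that $\cO\otimes_R-$ is exact. We write $\Rep G$ for the category of all $\cO$-comodules in $(\Mod R)^a$.
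\end{Def}

An almost fibre functor is faithful, since $\one$ embeds in $X\otimes X^*$ whenever $X\neq0$.

Let a finite group $G$ act on an object $M$. We write $M^G$ for the invariants and $M_G$ for the coinvariants. For $H\le G$, the transfer $\Tr_H^G\colon M^H\to M^G$ is the sum over a set of representatives of $G/H$. Put $\Gamma^dX=(X^{\otimes d})^{S_d}$ and $\Sym^dX=(X^{\otimes d})_{S_d}$. For $p>0$, put
\[
\widehat H^0(C_p,M)=M^{C_p}/\Tr_1^{C_p}M,\qquad \Phi X=\widehat H^0(C_p,X^{\otimes p}).
\]
The projection onto $\Sym^pX$ kills the image of $\Tr_1^{C_p}$, so it induces a natural morphism $\nu_X\colon\Phi X\to\Sym^pX$.

Following \cite{Co1}, let $\Fr_+X$ be the image of $\Gamma^pX$ in $\Sym^pX$. The category $\cC$ is \emph{Frobenius exact} if $\Fr_+$ is exact. For equivalent definitions see \cite[Theorem~C]{Co1} and \cite[\S7]{EO}.

\begin{Lemma}\label{phi}
The functor $\Phi$ is additive, and the image of $\nu_X$ is $\Fr_+X$. If $p=2$ then $\nu_X$ is a monomorphism.
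\end{Lemma}

\begin{proof}
The morphism $(f+g)^{\otimes p}-f^{\otimes p}-g^{\otimes p}$ has the form $\sum_{c\in C_p}chc^{-1}$, so it sends invariants to transfers. This gives additivity. We have $\Gamma^pX\subseteq(X^{\otimes p})^{C_p}$, and $\Tr_{C_p}^{S_p}$ becomes multiplication by $(p-1)!\neq0$ in $\Sym^pX$. Hence these two subobjects have the same image. If $p=2$ then $\Sym^2X$ is the cokernel of $\Tr_1^{C_2}$ on $X^{\otimes2}$, which proves the last claim.
\end{proof}

\begin{Def}
We say that $\cC$ satisfies \emph{condition} (F) if either $p=0$, or $p>0$ and
\begin{itemize}
\item[(F1)] the functor $\Phi$ is exact;
\item[(F2)] $\nu_X$ is a monomorphism for every $X\in\cC$.
\end{itemize}
\end{Def}

By Lemma~\ref{phi}, for $p>0$ condition (F) says that $\cC$ is Frobenius exact and satisfies (F2).

\begin{Prop}\label{necessary}
A tensor category with an almost fibre functor satisfies \emph{(F)}.
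\end{Prop}

\begin{proof}
Assume $p>0$, and let $\omega$ be an almost fibre functor over $R$. The functor $\widetilde\m\otimes_V-$ is exact and kills almost zero modules. So it induces an exact functor $(\Mod R)^a\to\Mod R$, denoted $M\mapsto M_!$, and $(M_!)^a\cong M$. Set $P_X=\omega(X)_!$. As $\omega(X)$ is dualizable, tensoring with it is exact. Since $P_X\otimes_RN\cong(\omega(X)\otimes_RN^a)_!$, the module $P_X$ is flat.

Define $\Phi$ and $\nu$ for $R$-modules and for almost modules by the same formulas as above. They commute with $\omega$ and with $N\mapsto N^a$, because these functors are exact and symmetric monoidal. For an $R$-module $P$, let $P^{(1)}$ be its base change along the Frobenius of $R$. The rule $x\mapsto x^{\otimes p}$ induces a natural map $P^{(1)}\to\Phi P$. If $P$ is free, then $C_p$ permutes a basis of $P^{\otimes p}$; it follows that this map is bijective and that $\nu_P$ is injective. By Lazard's theorem the same holds for all flat $P$.

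Thus $\omega(\nu_X)$ is a monomorphism. Moreover, a short exact sequence in $\cC$ gives a short exact sequence of flat modules $P_X$, which stays exact under base change. Thus $\omega\Phi$ is exact. Since $\omega$ is exact and faithful, (F2) and (F1) follow.
\end{proof}

\section{A chain of wreath products}\label{sec:wreath}

In this section $\cC$ satisfies (F). In the first two lemmas $p>0$.

\begin{Lemma}\label{monoidal}
The natural morphism $\Phi X\otimes\Phi Y\to\Phi(X\otimes Y)$ is an isomorphism for all $X,Y\in\cC$.
\end{Lemma}

\begin{proof}
Let $M=\Omega(X^{\otimes p})$ and $M'=\Omega(Y^{\otimes p})$. By (F2), the map $\widehat H^0(C_p,M)\to M_{C_p}$ is injective. This fails for a Jordan block of size strictly between $1$ and $p$. Hence $M$ is the sum of a trivial and a free $kC_p$-module, and so is $M'$. For such modules
\[
\widehat H^0(C_p,M)\otimes\widehat H^0(C_p,M')\longrightarrow\widehat H^0(C_p,M\otimes M')
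\]
is bijective. By \eqref{compare}, the corresponding morphism for $X^{\otimes p}\boxtimes Y^{\otimes p}$ is an isomorphism, and then so is its image in $\cC$.
\end{proof}

Define subgroups $P_j\le W_j\le S_{p^j}$ by $P_0=W_0=1$, $P_{j+1}=P_j\wr C_p$ and $W_{j+1}=W_j\wr S_p$. Then $P_j$ is a transitive Sylow $p$-subgroup of $S_{p^j}$, and its normalizer is contained in $W_j$ \cite[\S1.1]{Co1}. The use of these groups to study iterated Frobenius twists comes from \cite{Co1,CEO}.

For $X\in\cC$ put $I_jX=(X^{\otimes p^j})^{P_j}$, so that $I_{j+1}X=((I_jX)^{\otimes p})^{C_p}$. We define natural morphisms $\theta_j\colon I_jX\to\Phi^jX$ by taking $\theta_0$ to be the identity and $\theta_{j+1}$ to be the composite
\[
I_{j+1}X\longrightarrow\Phi(I_jX)\xrightarrow{\ \Phi\theta_j\ }\Phi^{j+1}X .
\]
By (F1) they are epimorphisms.

\begin{Lemma}\label{theta}
Let $X,Y\in\cC$, let $j\ge0$ and set $M=X^{\otimes p^j}$. Then
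\begin{itemize}
\item[(i)] $\theta_j$ has the same kernel as the canonical morphism $q\colon I_jX\to M_{W_j}$.
\item[(ii)] $\ker\theta_j=\sum_H\Tr_H^{P_j}M^H$, where $H$ runs over the intransitive subgroups of $P_j$.
\item[(iii)] $\theta_j$ maps $\Gamma^{p^j}X$ onto $\Phi^jX$.
\item[(iv)] $\theta_j$ maps the subobject $\Gamma^{p^j}X\otimes I_jY$ of $I_j(X\otimes Y)$ onto $\Phi^j(X\otimes Y)$.
\end{itemize}
\end{Lemma}

\begin{proof}
We prove (i) and (ii) by induction, the case $j=0$ being trivial.

(i). Suppose that $q=\iota\theta_j$ with $\iota$ a monomorphism. The coinvariants of $W_{j+1}$ on $M^{\otimes p}$ are $\Sym^p(M_{W_j})$, and the canonical morphism for $j+1$ is
\[
I_{j+1}X\xrightarrow{\theta_{j+1}}\Phi^{j+1}X\xrightarrow{\Phi\iota}\Phi(M_{W_j})\xrightarrow{\ \nu\ }\Sym^p(M_{W_j}).
\]
The last two arrows are monomorphisms, by (F1) and (F2).

(ii). Suppose that $\bigoplus_HM^H\to I_jX\to\Phi^jX\to0$ is exact. Applying $\Phi$, we find that $\ker\Phi\theta_j$ is the sum of the images of the morphisms $\Phi(\Tr_H^{P_j})$. The object $\Phi(M^H)$ is a quotient of $(M^{\otimes p})^{H\wr C_p}$, and on this object $(\Tr_H^{P_j})^{\otimes p}$ is the transfer from $H\wr C_p$ to $P_{j+1}$. On the other hand, the kernel of $I_{j+1}X\to\Phi(I_jX)$ is the image of the transfer from the base group $P_j\times\dots\times P_j$. The base group and the groups $H\wr C_p$ are intransitive, so $\ker\theta_{j+1}$ is contained in the required sum. Conversely, an intransitive subgroup of $P_{j+1}$ has index divisible by $p$. Its transfer is therefore killed by $q$, and (i) applies.

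(iii). Write $P=P_j$ and $G=S_{p^j}$. By the Mackey formula, on $M^P$ we have
\[
\Tr_P^G=\sum_{g\in P\backslash G/P}\Tr^P_{P\cap gPg^{-1}}\circ\, g .
\]
If $g\notin N_G(P)$, the corresponding term is a transfer from a proper subgroup of $P$, and $q$ kills it. If $g\in N_G(P)\le W_j$, then $qg=q$. Hence $q\Tr_P^G=[N_G(P):P]\,q$. By (i), $\theta_j\Tr_P^G$ is a nonzero multiple of $\theta_j$. As $\Tr_P^G$ takes values in $\Gamma^{p^j}X$, the claim follows.

(iv). Iterating Lemma~\ref{monoidal} gives an isomorphism $\Phi^jX\otimes\Phi^jY\cong\Phi^j(X\otimes Y)$. By naturality and induction on $j$, it identifies $\theta_j\otimes\theta_j$ with the restriction of $\theta_j$ to $I_jX\otimes I_jY$. Now use (iii).
\end{proof}

For a composition $\lambda=(\lambda_1,\dots,\lambda_r)$ of $d$, let $S_\lambda\le S_d$ be the Young subgroup. Put $\Gamma^\lambda X=\bigotimes_i\Gamma^{\lambda_i}X=(X^{\otimes d})^{S_\lambda}$ and $\Sym^\lambda X=\bigotimes_i\Sym^{\lambda_i}X$. For vector spaces, the next result is a weak form of the characteristic free Cauchy formula; cf.~\cite{ABW}.

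\begin{Prop}\label{cauchy}
For all $X,Y\in\cC$ and $d\ge1$, the transfers $\Tr_{S_\lambda}^{S_d}$ define an epimorphism
\[
\bigoplus_\lambda\Gamma^\lambda X\otimes\Gamma^\lambda Y\longrightarrow\Gamma^d(X\otimes Y),
\]
where $\lambda$ runs over the compositions of $d$.
\end{Prop}

\begin{proof}
If $p=0$, the summand with $\lambda=(1,\dots,1)$ already maps onto. Let $p>0$ and argue by induction on $d$. Put $Z=X\otimes Y$ and $M=Z^{\otimes d}$, and let $J\subseteq\Gamma^dZ$ be the image.

By induction and transitivity of transfers, $J$ contains the transfer of $\Gamma^aZ\otimes\Gamma^bZ=M^{S_a\times S_b}$ whenever $a+b=d$ and $a,b>0$. An intransitive subgroup $H$ is conjugate to a subgroup of some such $S_a\times S_b$. Hence $\Tr_H^{S_d}M^H\subseteq J$ for every intransitive $H$.

Let $P$ be a Sylow $p$-subgroup of $S_d$. Its index is invertible in $k$, so $\Gamma^dZ=\Tr_P^{S_d}M^P$. If $d$ is not a power of $p$, then $P$ is intransitive and we are done. If $d=p^j$, take $P=P_j$. By parts (ii) and (iv) of Lemma~\ref{theta},
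\[
M^P=\Gamma^dX\otimes I_jY+\sum_{H\text{ intransitive}}\Tr_H^PM^H .
\]
On the first term $\Tr_P^{S_d}$ acts as $1\otimes\Tr_P^{S_d}$, so it takes values in $\Gamma^dX\otimes\Gamma^dY\subseteq J$. The other terms are sent to $J$ by the previous paragraph.
\end{proof}

The following lemma is due to Deligne for $p=0$ \cite[\S7]{D1} and to Coulembier for $p>0$ \cite[\S3]{Co1}. We include the short proof.

\begin{Lemma}\label{splitting}
There is a nonzero algebra $A_0$ in $\Ind\cC$ such that, for every epimorphism $f\colon X\to\one$ in $\cC$, the morphism of $A_0$-modules $A_0\otimes X\to A_0$ splits.
\end{Lemma}

\begin{proof}
The morphism $\Gamma^df$ is nonzero for arbitrarily large $d$. For $p=0$ this is clear, and for $d=p^j$ it follows from (F1) and Lemma~\ref{theta}(iii). Dually, $f^*\colon\one\to X^*$ is not nilpotent in $\Sym X^*$. Therefore
\[
A_f=\Sym X^*/(f^*-1)\cong\varinjlim(\Sym^dX^*,f^*)
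\]
is nonzero. The coevaluation $\one\to X\otimes X^*\to X\otimes A_f$ splits $f$ over $A_f$. Let $A_0$ be the tensor product of the algebras $A_f$, that is, the direct limit of their finite tensor products.
\end{proof}

\section{Factoring a nilpotent scalar through a free module}\label{sec:factor}

We continue to assume (F). Fix $X\in\cC$ and consider the graded algebras
\[
S=\Sym(X^*\otimes X),\qquad B=\Sym X^*\otimes\Sym X ,
\]
where $X$ and $X^*$ have degree $1$, so that the generators of $S$ have degree $2$. There is an obvious morphism of algebras $S\to B$. Declaring its generators primitive makes $S$ a cocommutative Hopf algebra. Hence a tensor product of $S$-modules is an $S$-module, and each $B^{\otimes n}$ is an $S$-algebra.

All graded modules in this section live in non-negative degrees. For graded $S$-modules $M$ and $N$, let $\Tor^S_i(M,N)$ be the homology of the bar complex $M\otimes S^{\otimes\bullet}\otimes N$. Since $\otimes$ is exact, there are long exact sequences in both variables. We say that $M$ is \emph{flat below $r$} if $\Tor_i^S(M,N)$ vanishes in degrees less than $r$, for all $N$ and all $i>0$. This property is preserved by extensions, depends only on $M/M_{\ge r}$, and holds for the free modules $S\otimes U$.

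\begin{Lemma}\label{flat}
Let $e\ge1$ and $n=2e^2$. Then $B^{\otimes n}$ is flat below $2e$.
\end{Lemma}

\begin{proof}
Set $B'=B^{\otimes e}$. In degree $2d$, the morphism $S\to B'$ has components
\[
\Sym^d(X^*\otimes X)\longrightarrow\Sym^\lambda X^*\otimes\Sym^\lambda X ,
\]
where $\lambda$ runs over the sequences of $e$ non-negative integers with sum $d$. The coproduct of $S$ is a sum over shuffles, so these components are the transposes of the transfers in Proposition~\ref{cauchy} for the pair $X$, $X^*$. If $d\le e$ then every composition of $d$ occurs. Hence $S\to B'$ is a monomorphism in degrees at most $2e$.

Let $\overline S$ be its image and let $Q=B'/\overline S$. Then $Q_0=0$. The $S$-module $B^{\otimes n}=(B')^{\otimes2e}$ has a finite filtration whose factors are $Q^{\otimes2e}$ and
\[
Q^{\otimes i}\otimes\overline S\otimes(B')^{\otimes(2e-i-1)},\qquad0\le i<2e .
\]
The factor $Q^{\otimes 2e}$ is zero in degrees less than $2e$. In these degrees, each of the other factors agrees with a module $S\otimes M$ carrying the diagonal action. Such a module is free, by the usual isomorphism $a\otimes m\mapsto\sum a_{(1)}\otimes a_{(2)}m$, whose inverse is given by the antipode. So all the factors are flat below $2e$.
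\end{proof}

\begin{Prop}\label{nilpotent}
Let $X\in\cC$, let $e\ge1$ and put $\Lambda=k[s]/(s^e)$. There is a $\Lambda$-algebra $D$ in $\Ind\cC$ such that
\begin{itemize}
\item[(i)] multiplication by $s$ on the $D$-module $D\otimes X$ factors through $D^{n}$, where $n=2e^2$;
\item[(ii)] $N\to N\otimes_\Lambda D$ is a monomorphism for every $\Lambda$-module $N$ in $\Ind\cC$.
\end{itemize}
\end{Prop}

\begin{proof}
Give $s$ degree $2$, and make $k[s]$ a graded $S$-algebra by means of the morphism $s\cdot\mathrm{ev}\colon X^*\otimes X\to k[s]$. Put $E=B^{\otimes n}\otimes_Sk[s]$ and $D=E/s^eE$.

(i). The $n$ copies of $B$ give morphisms $x_l\colon X\to D$ and $y_l\colon X^*\to D$. By construction, $\sum_ly_l\cdot x_l=s\cdot\mathrm{ev}$ as morphisms $X^*\otimes X\to D$. The $x_l$ define a $D$-linear morphism $D\otimes X\to D^n$. By duality, the $y_l$ define a $D$-linear morphism $D^n\to D\otimes X$. The relation says that the composite is multiplication by $s$.

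(ii). Tensor $B^{\otimes n}$ over $S$ with the exact sequence $0\to sk[s]\to k[s]\to k\to0$. By Lemma~\ref{flat}, multiplication by $s$ is a monomorphism $E_{d-2}\to E_d$ for $d<2e$. Since $E_0=\one$, and since $D$ agrees with $E$ in degrees less than $2e$, the elements $1,s,\dots,s^{e-1}$ are nonzero in $D$. They have different degrees, so $\Lambda\to D$ is a monomorphism.

Consider the endomorphism $\tau=\sum_{i=0}^{e-1}s^i\otimes s^{e-1-i}$ of $N\otimes D$. We have $\tau(s\otimes1-1\otimes s)=0$, so $\tau$ induces a morphism $N\otimes_\Lambda D\to N\otimes D$. Its composite with $N\to N\otimes_\Lambda D$ factors as
\[
N\longrightarrow N\otimes\Lambda\longrightarrow N\otimes D .
\]
The first arrow is split by taking the coefficient of $s^{e-1}$, and the second is a monomorphism. This proves (ii).
\end{proof}

We now do this for all objects and for all the elements of an idempotent ideal at once.

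\begin{Cor}\label{algebra}
Let $V\supseteq k$ be a non-discrete valuation ring of rank one with maximal ideal $\m$, and let $0\ne\pi\in\m$. There is a $V/\pi V$-algebra $A$ in $\Ind\cC$ such that
\begin{itemize}
\item[(i)] $V/\pi V\to A$ is a monomorphism;
\item[(ii)] every epimorphism $X\to\one$ in $\cC$ splits over $A$;
\item[(iii)] for all $X\in\cC$ and $\varepsilon\in\m$, multiplication by $\varepsilon$ on $A\otimes X$ factors through $A^n$ for some $n$.
\end{itemize}
\end{Cor}

\begin{proof}
Write $\overline V=V/\pi V$. For each pair $(X,\varepsilon)$, with $X$ in a skeleton of $\cC$, choose $e$ with $\varepsilon^e\in\pi V$. Let $\Lambda$ and $D$ be as in Proposition~\ref{nilpotent}, map $\Lambda$ to $\overline V$ by $s\mapsto\varepsilon$, and put $D(X,\varepsilon)=\overline V\otimes_\Lambda D$. With $A_0$ as in Lemma~\ref{splitting}, let $A$ be the tensor product over $\overline V$ of $\overline V\otimes A_0$ and of all the $D(X,\varepsilon)$. Then (ii) and (iii) hold.

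The morphism $\overline V\to\overline V\otimes A_0$ is a monomorphism. By Proposition~\ref{nilpotent}(ii), so is
\[
N\longrightarrow N\otimes_{\overline V}D(X,\varepsilon)=N\otimes_\Lambda D
\]
for every $\overline V$-module $N$ in $\Ind\cC$. Hence $\overline V$ embeds in each finite tensor product, and so it embeds in their direct limit $A$.
\end{proof}

\section{Constructing the group scheme}\label{sec:reconstruct}

In the next two lemmas $\cC$ satisfies (F), the algebra $A$ is as in Corollary~\ref{algebra}, and $R=\Inv A$. This is an ordinary commutative ring containing $V/\pi V$. Since $\m$ is not principal, $\m R\neq0$. Let $\Mod A$ be the category of $A$-modules in $\Ind\cC$. The functor $\Inv\colon\Mod A\to\Mod R$ has the symmetric monoidal left adjoint $L=A\otimes_R-$.

\begin{Lemma}\label{equivalence}
The functor $\Inv$ is exact on $\Mod A$. The functors $L$ and $\Inv$ induce inverse symmetric monoidal equivalences between $(\Mod R)^a$ and $(\Mod A)^a$.
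\end{Lemma}

\begin{proof}
Let $N\to N'$ be an epimorphism of $A$-modules, and let $u\colon\one\to N'$. There are an epimorphism $X\to\one$ in $\cC$ and a morphism $X\to N$ lying over $u$. Corollary~\ref{algebra}(ii) then gives a lifting $\one\to A\otimes X\to N$ of $u$. So $\Inv$ is exact.

Both composites of $L$ and $\Inv$ are now right exact and commute with direct sums. The unit $M\to\Inv LM$ is an isomorphism for $M=R$, and hence for every $M$.

The counit $\kappa_N\colon L\Inv N\to N$ is an isomorphism for $N=A^n$. Let $N=A\otimes X$ and $\varepsilon\in\m$, and write $\varepsilon=\beta\alpha$ with $\alpha\colon N\to A^n$ and $\beta\colon A^n\to N$. By naturality, $g=(L\Inv\beta)\,\kappa_{A^n}^{-1}\,\alpha$ satisfies $\kappa_Ng=\varepsilon$ and $g\kappa_N=\varepsilon$. By Lemma~\ref{almostiso}, $\kappa_N$ is an almost isomorphism. Every $A$-module is the cokernel of a morphism between direct sums of modules $A\otimes X$, so $\kappa_N$ is an almost isomorphism for all $N$. Thus $L$ induces an equivalence. As $L$ is symmetric monoidal, so is its inverse.
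\end{proof}

In particular, $X\mapsto\Inv(A\otimes X)^a$ is an almost fibre functor. To get a group scheme we extend it to $\cC_R^a$.

\begin{Lemma}\label{faithful}
The symmetric monoidal functor
\[
F\colon\cC_R^a\longrightarrow(\Mod R)^a,\qquad F(N)=\Inv(A\otimes_RN),
\]
is exact and faithful.
\end{Lemma}

\begin{proof}
For $X\in\cC$ put $P_X=\Inv(A\otimes X)$. Each $\varepsilon\in\m$ acts on $P_X$ through a free $R$-module, so $\Tor_1^R(P_X,M)$ is almost zero for every $R$-module $M$.

For $N\in\cC_R$, let $T_i(N)$ be the homology of the bar complex $\Inv(A\otimes R^{\otimes\bullet}\otimes N)$. By Lemma~\ref{equivalence}, the terms of this complex are exact functors of $N$, and they commute with colimits. So the $T_i$ have long exact sequences and commute with direct limits. Moreover $T_0(N)=\Inv(A\otimes_RN)$, and $T_i(X\otimes M)=\Tor_i^R(P_X,M)$ for $X\in\cC$ and $M\in\Mod R$.

The socle series of $N$ in $\Ind\cC$ is stable under $R$. Its union is $N$, because the objects of $\cC$ have finite length. Since $k$ is algebraically closed, each factor of the series is a direct sum of modules $X\otimes M$ with $X$ simple and $M\in\Mod R$. It follows that $T_1(N)$ is almost zero for every $N$. Hence $F$ is exact.

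Suppose that $N$ is not almost zero. Then it has a subquotient $X\otimes M$ as above with $M$ not almost zero. By Lemma~\ref{equivalence}, the evaluation of $X$ induces an epimorphism $P_{X^*}\otimes_RP_X\to R$ in $(\Mod R)^a$. So $F(X\otimes M)=(P_X\otimes_RM)^a$ is nonzero, and by exactness $F(N)\ne0$.
\end{proof}

\begin{Th}\label{main}
For a tensor category $\cC$ over $k$ the following statements are equivalent:
\begin{itemize}
\item[(i)] $\cC$ satisfies \emph{(F)}. That is, either $p=0$, or $\cC$ is Frobenius exact and $\widehat H^0(C_p,X^{\otimes p})\to\Sym^pX$ is a monomorphism for every $X\in\cC$.
\item[(ii)] $\cC$ has an almost fibre functor, for some basic setup.
\item[(iii)] For every non-discrete valuation ring $V\supseteq k$ of rank one and every nonzero $\pi$ in its maximal ideal, there are a ring $R\supseteq V/\pi V$, a flat affine group scheme $G$ over $R^a$ and an $R$-linear symmetric monoidal equivalence
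\[
\cC_R^a\simeq\Rep G .
\]
\end{itemize}
\end{Th}

\begin{proof}
$(i)\Rightarrow(iii)$. Let $A$, $R$ and $F$ be as above. By Lemma~\ref{equivalence}, $F$ has the right adjoint $U(M)=A\otimes_RM$. This functor is exact, being an equivalence followed by restriction of scalars. By Lemma~\ref{faithful} and Beck's theorem, $F$ identifies $\cC_R^a$ with the category of coalgebras over the comonad $FU$.

Put $\cO=\Inv(A\otimes_RA)^a$, a commutative algebra in $(\Mod R)^a$. Since $\Inv$ commutes with colimits of $A$-modules,
\[
FU(M)=\Inv(A\otimes_RA\otimes_RM)\cong\cO\otimes_RM .
\]
In particular, $\cO$ is flat. As in faithfully flat descent, the comonad structure comes from the Hopf algebroid $(A,A\otimes_RA)$. Its counit is the multiplication, its antipode is the symmetry, and its coproduct is the morphism
\[
A\otimes_RA\longrightarrow A\otimes_RA\otimes_RA=(A\otimes_RA)\otimes_A(A\otimes_RA)
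\]
that inserts $1$ in the middle. By Lemma~\ref{equivalence}, $\Inv$ carries the right hand side to $\cO\otimes_R\cO$. So $(R^a,\cO)$ is a Hopf algebroid in $(\Mod R)^a$. Its two unit maps coincide, because the tensor products are taken over $R$. Therefore $\cO$ is a flat commutative Hopf algebra and defines a group scheme $G$, and the coalgebras over $FU$ are the objects of $\Rep G$.

The coaction on $F(N)$ is obtained by applying $F$ to the unit $N\to UF(N)$, which is a monoidal transformation. So the equivalence is symmetric monoidal.

$(iii)\Rightarrow(ii)$. Such rings $V$ exist; for instance, localize $k[t^r:0<r\in\mathbb Q]$ at the ideal generated by the $t^r$. Compose $X\mapsto R\otimes X$ with the equivalence and with the forgetful functor of $\Rep G$, which is exact because $G$ is flat.

$(ii)\Rightarrow(i)$ is Proposition~\ref{necessary}.
\end{proof}

In characteristic $2$ we have $\Ver_2=\Vect$, and \cite[Theorem~1.1]{CEO} says that a tensor category of moderate growth is Frobenius exact if and only if it is Tannakian. Theorem~\ref{main} and Lemma~\ref{phi} give the statement for arbitrary growth.

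\begin{Cor}\label{two}
Let $p=2$. A tensor category $\cC$ is Frobenius exact if and only if it has an almost fibre functor. In this case $\cC_R^a\simeq\Rep G$ for a flat affine group scheme $G$ over a nonzero almost ring $R^a$.
\end{Cor}

\begin{Rem}
Working modulo $\pi$ cannot be avoided. Suppose that $\omega$ is an almost fibre functor over $R$ and that some $\varepsilon\in\m$ is not nilpotent in $R$. Inverting $\varepsilon$ turns $\omega$ into an ordinary fibre functor over the nonzero ring $R[1/\varepsilon]$, so $\cC$ is Tannakian.
\end{Rem}

\section{An application: representations of the symmetric groups}\label{sec:young}

Assume that $p>0$. The braiding makes $\Omega(X^{\otimes d})$ a $kS_d$-module, and question (Q1) of \cite{Co2} asks which modules arise in this way. For $\Vect$ the indecomposable summands that occur are the \emph{Young modules}, that is, the indecomposable summands of the modules $k[S_d/S_\lambda]$. For Frobenius exact categories of moderate growth the question reduces to $\Ver_p$ by \cite{CEO}. As noted in \cite[\S5.1]{Co2}, this argument is not available for faster growth.

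\begin{Th}\label{young}
For a Frobenius exact tensor category $\cC$ the following statements are equivalent:
\begin{itemize}
\item[(i)] $\cC$ has an almost fibre functor.
\item[(ii)] $\Omega(X^{\otimes d})$ is a direct sum of Young modules for all $X\in\cC$ and all $d\geq1$.
\item[(iii)] $\Omega(X^{\otimes p})$ is a direct sum of Young modules for all $X\in\cC$.
\end{itemize}
If $p=2$, these statements always hold.
\end{Th}

\begin{proof}
$(i)\Rightarrow(ii)$. By Proposition~\ref{necessary}, $\cC$ satisfies (F). Put $M=\Omega(X^{\otimes d})$ and $\Omega'(Y)=\Omega(Y^*)^*$, so that $\Omega'((X^*)^{\otimes d})=M^*$. Apply Proposition~\ref{cauchy} to $X$ and $X^*$, and transport the result along \eqref{compare}. We find that the transfers
\[
\bigoplus_\lambda M^{S_\lambda}\otimes(M^*)^{S_\lambda}\longrightarrow(M\otimes M^*)^{S_d}=\End_{kS_d}(M)
\]
are jointly surjective. The image of $m\otimes\varphi$ is the map $x\mapsto\sum_{g\in S_d/S_\lambda}\varphi(g^{-1}x)\,gm$, which factors through $k[S_d/S_\lambda]$. So the identity of $M$ factors through a finite direct sum of such modules, and the Krull--Schmidt theorem gives (ii).

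$(ii)\Rightarrow(iii)$ is trivial.

$(iii)\Rightarrow(i)$. The map $\widehat H^0(C_p,M)\to M_{S_p}$ is a transformation of additive functors of the $kS_p$-module $M$. It is injective for $M=(k^p)^{\otimes p}$, and hence for its summands, which include all Young modules. So (F2) holds, and Theorem~\ref{main} applies.

The last assertion follows from Corollary~\ref{two}.
\end{proof}

Etingof \cite{Et} calls an object \emph{Koszul} if its Koszul complex is a resolution of $\one$, and he uses this property to prove a Poincar\'e--Birkhoff--Witt theorem.

\begin{Cor}
If $\cC$ satisfies \emph{(F)}, then every object of $\cC$ is Koszul. In particular, this holds in every Frobenius exact tensor category of characteristic $2$.
\end{Cor}

\begin{proof}
The part of degree $d\geq1$ of the Koszul complex of $X$ is built from $X^{\otimes d}$ by taking kernels, images and cokernels of matrices over $kS_d$. So $\Omega$ of its homology is an additive functor of the $kS_d$-module $\Omega(X^{\otimes d})$. This functor vanishes on $(k^d)^{\otimes d}$, because vector spaces are Koszul. Hence it vanishes on all Young modules, and Theorem~\ref{young} applies.
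\end{proof}

\begin{Exs}
(1) Suppose that $\cC$ has an exact faithful symmetric monoidal functor to an ultraproduct of categories of finite dimensional vector spaces over fields of characteristic $p$. Then (F1) and (F2) hold, since they hold in each factor. This applies to the interpolation categories $\Rep GL_t$ and $\Rep S_t$, $t\in\mathbb Z_p$, that are defined by ultraproducts; see \cite{EHO}. So Theorem~\ref{main} describes them by group schemes, although they are not of moderate growth.

(2) Let $p$ be odd and let $X$ be the odd line in the category of super vector spaces. Then $\Phi X=X^{\otimes p}\ne0$ and $\Sym^pX=0$. So neither this category nor $\Ver_p$, which contains it, has an almost fibre functor. In characteristic zero, by contrast, Theorem~\ref{main} applies to super vector spaces.

(3) The categories $\Ver_{p^n}$ with $n\ge2$ are not Frobenius exact \cite{BEO,CEO}, so they have no almost fibre functor either.
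\end{Exs}

\end{document}
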